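\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}

\title{Weak subconvexity with absolute exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $L(\frac12,\pi)\ll_m C^{1/4}(\log C)^{-1/2-1/(24m+4)}$ for every unitary cuspidal automorphic representation $\pi$ of $\mathrm{GL}_m$ over $\mathbb Q$, where $C$ is the analytic conductor. The previous unconditional exponent of the logarithm, due to Soundararajan and Thorner, was $10^{-17}m^{-3}$. In their bound for Rankin--Selberg $L$-functions we replace the exponent by $1/49$ in all degrees. Under a weak Ramanujan hypothesis we replace the factor $(\log C)^\eps$ in Soundararajan's bound by $\log\log C$.
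\end{abstract}

\maketitle

\section{Introduction}

Let $\cA(m)$ be the set of cuspidal automorphic representations of $\mathrm{GL}_m$ over $\mathbb Q$ with unitary central character. We write $C$ for the analytic conductor of the $L$-function under discussion, and $-L'/L(s)=\sum\lambda(n)\Lambda(n)n^{-s}$.

\subsection*{Previous results}
The convexity bound for $L(\frac12)$, in the sharp form due to Heath-Brown \cite{HB}, has size $C^{1/4}$. A power of $C$ can be saved in special families, for instance for $m\le2$ \cite{MV} and for standard $L$-functions in the $t$-aspect \cite{N}. To our knowledge, the best general results are the following.

Soundararajan \cite{S} assumed the weak Ramanujan hypothesis $\sum_{x<n\le ex}|\lambda(n)|^2\Lambda(n)/n\ll1$ for all $x\ge1$, and proved
\begin{equation}\label{old1}
L(\tfrac12)\ll_\eps C^{1/4}(\log C)^{-1+\eps}.
\end{equation}
If $\pi\in\cA(m)$ satisfies the Ramanujan conjecture, $\pi'\in\cA(m')$, and $L(s,\pi\times\pi')$ is entire, Wattanawanichkul \cite{W} proved
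\begin{equation}\label{old2}
L(\tfrac12,\pi\times\pi')\ll_{m,m',\eps} C(\pi')^{\eps}\,C^{1/4}(\log C)^{-1+\eps}.
\end{equation}
With no Ramanujan hypothesis, Soundararajan and Thorner \cite{ST} proved
\begin{equation}\label{old3}
L(\tfrac12)\ll_d |L(\tfrac32)|^2\,C^{1/4}(\log C)^{-1/(10^{17}d^3)}
\end{equation}
for an axiomatic class $\mathcal S(d)$. This class contains every $L(s,\pi)$, with $d=m$ and $L(\frac32)\ll_m1$, and every $L(s,\pi\times\pi')$, with $d=mm'$. Their main tool was the estimate $N(\sigma,T)\ll_d(CT)^{10^7d^3(1-\sigma)}$ for the number of nontrivial zeros $\beta+i\gamma$ with $\beta>\sigma$ and $|\gamma|\le T$.

\subsection*{New results}
Our main theorem raises the exponent $10^{-17}m^{-3}$ above $1/2$.

\begin{thm}\label{T1}
For every $\pi\in\cA(m)$,
\[
L(\tfrac12,\pi)\ll_m \frac{C^{1/4}}{(\log C)^{\frac12+\frac1{24m+4}}}.
\]
\end{thm}

The same method sharpens \eqref{old1} and \eqref{old2}.

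\begin{thm}\label{T2}
\textup{(a)} Let $L$ be an $L$-function in the sense of Section~\ref{conv}, with parameters $d,\vartheta$. If $\sum_{n\le x}|\lambda(n)|\Lambda(n)\le Bx$ for all $x\ge1$, then
\[
L(\tfrac12)\ll_{d,\vartheta,B} C^{1/4}\,\frac{\log\log C}{\log C}.
\]
\textup{(b)} Let $\pi\in\cA(m)$ be tempered at every prime, and let $\pi'\in\cA(m')$ be arbitrary. Then
\[
L(\tfrac12,\pi\times\pi')\ll_{m,m'} C^{1/4}\,\frac{\log\log C+\sqrt{\log C(\pi'\times\widetilde\pi')}}{\log C}\ll_{m,m'}\frac{C^{1/4}}{\sqrt{\log C}}.
\]
\end{thm}

The hypothesis in (a) follows from the weak Ramanujan hypothesis by Cauchy--Schwarz. In (b), note that $\log C(\pi'\times\widetilde\pi')\ll\log C(\pi')$.

For arbitrary Rankin--Selberg $L$-functions we obtain exponents independent of the degree.

\begin{thm}\label{T3}
For all $\pi\in\cA(m)$ and $\pi'\in\cA(m')$,
\[
L(\tfrac12,\pi\times\pi')\ll_{m,m'}|L(\tfrac32,\pi\times\pi')|^2\frac{C^{1/4}}{(\log C)^{1/49}},
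\]
and $N(\sigma,T)\ll_{m,m',T}C^{25(1-\sigma)}$ for $\frac12\le\sigma\le1$. For the whole class $\mathcal S(d)$, the same bounds hold with $1/(900d^3)$ in place of $1/49$ and $450d^3$ in place of $25$.
\end{thm}

We do not remove the factor $|L(\frac32)|^2$ from the general Rankin--Selberg bound. Also, unlike that of \cite{ST}, our density estimate is not uniform in $T$.

\subsection*{Method}
Theorems \ref{T1} and \ref{T2} use no zero density estimate. Dividing $L(s)$ by $L(1+s)\overline L(2-s)$ essentially removes its modulus on both edges of the critical strip and leaves its phase. The central value thus becomes a Fourier coefficient, at frequency $\frac12\log C$, of the unimodular function $L(1+it)/\overline{L(1+it)}$. One integration by parts already gives the exponent $1/2$. A second one, together with a sieve, gives the rest.

Theorem \ref{T3} follows the plan of \cite{ST}, which combines Selberg's sieve, a log-free density estimate and Heath-Brown's use of Jensen's formula. There are two changes. We sieve with each prime power treated as an independent prime, which makes the range of the sieve independent of the degree. We also detect zeros with a Blaschke product instead of Tur\'an's power sums.

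\section{Conventions and quoted facts}\label{conv}

Write $\overline f(s)=\overline{f(\bar s)}$. Fix $d\ge1$ and $0<\vartheta\le\frac12$. An \emph{$L$-function} is a product
\[
L(s)=\prod_p\prod_{j=1}^d(1-\alpha_j(p)p^{-s})^{-1},\qquad|\alpha_j(p)|\le p^{1-\vartheta},
\]
with the following two properties. First, $\sum\lambda(n)\Lambda(n)n^{-s}$ converges absolutely for $\Re s>1$, where $\lambda(p^k)=\sum_j\alpha_j(p)^k$. Second, there are $q\ge1$, complex numbers $\mu_j$ with $\Re\mu_j\ge-1+\vartheta$, and real numbers $\tau_1,\dots,\tau_r$ with $0\le r\le d$, such that
\[
\xi(s)=L_\infty(s)L(s)\prod_{j=1}^r(s-i\tau_j)(s-1-i\tau_j),\qquad L_\infty(s)=q^{s/2}\pi^{-ds/2}\prod_{j=1}^d\Gamma\Big(\frac{s+\mu_j}2\Big),
\]
is entire of order $1$, is nonzero at each $1+i\tau_j$, and satisfies $\xi(s)=\kappa\overline\xi(1-s)$ with $|\kappa|=1$. Put
\[
C=q\prod_j(3+|\mu_j|),\qquad Q=\log C,\qquad b_k=\sum_{e^k\le n<e^{k+1}}\frac{|\lambda(n)|\Lambda(n)}{n^{1+1/Q}}\quad(k\ge0).
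\]
This $C$ differs from the conductor in \cite{S,ST} by a bounded factor. Implied constants may depend on $d$ and $\vartheta$. The functions $L^{\pm1}$ and $L'/L$ are $O(1)$ for $\Re s\ge2$.

The zeros $\rho=\beta+i\gamma$ of $\xi$ satisfy $0\le\beta\le1$ and are symmetric under $\rho\mapsto1-\bar\rho$. We use the following standard consequences of the Hadamard product and Stirling's formula \cite[\S5.3]{IK}. There are $O(Q+\log(2+|t|))$ zeros with $|\gamma-t|\le1$, and for $s=\sigma+it$,
\begin{align}
\sum_\rho\Re\frac1{s-\rho}&=\frac Q2+\Re\frac{L'}L(s)+O\Big(\frac1{\sigma-1}+\log(2+|t|)\Big),\label{had}\\
\frac{L'}L(s)&=\sum_{|\gamma-t|\le1}\frac1{s-\rho}-\sum_{j=1}^r\frac1{s-1-i\tau_j}+O(Q+\log(2+|t|)).\label{pf}
\end{align}
Here \eqref{had} holds for $1<\sigma\le2$, and \eqref{pf} for $1-\vartheta/2\le\sigma\le2$.

Standard and Rankin--Selberg $L$-functions are $L$-functions in this sense, with $\vartheta$ depending only on $m,m'$ \cite[\S2]{ST}. Write $\lambda^*_\pi=\lambda_{\pi\times\widetilde\pi}$ and $Q_\pi^*=\log C(\pi\times\widetilde\pi)$. We quote Lemmas 2.1--2.3 of \cite{ST}, which rest in part on work of Bushnell--Henniart and of Brumley:
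\begin{gather}
Q^*_\pi\le2m\log C(\pi)+O(1),\qquad \frac{m'}mQ^*_\pi+\frac m{m'}Q^*_{\pi'}\le4\log C(\pi\times\pi')+O(1),\label{A1}\\
\lambda_\pi^*\ge0,\qquad|\lambda_\pi|^2\le\lambda^*_\pi,\qquad|\lambda_{\pi\times\pi'}|^2\le\lambda^*_\pi\lambda^*_{\pi'},\label{A2}\\
\sum_n\frac{\lambda^*_\pi(n)\Lambda(n)}{n^{1+\eta}}\le\frac1\eta+\frac{Q^*_\pi}2+O(1)\qquad(0<\eta\le1).\label{A3}
\end{gather}
Since $|\lambda_{\pi\times\pi'}|\le\frac12(\frac{m'}m\lambda^*_\pi+\frac m{m'}\lambda^*_{\pi'})$, these imply
\begin{equation}\label{A4}
\sum_n\frac{|\lambda_{\pi\times\pi'}(n)|\Lambda(n)}{n^{1+\eta}}\le\log C(\pi\times\pi')+O(1/\eta)\qquad(0<\eta\le1).
\end{equation}
Finally, the only pole of $L(s,\pi\times\widetilde\pi)$ is a simple pole at $s=1$. For fixed $\frac12\le\sigma<1$, Li's bound \cite[Theorem 2]{Li} and the Phragm\'en--Lindel\"of principle give
\begin{equation}\label{A5}
L(\sigma+it,\pi\times\widetilde\pi)\ll_{m,\sigma,\eps}\big(C(\pi\times\widetilde\pi)(1+|t|)^{m^2}\big)^{(1-\sigma)/2+\eps}.
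\end{equation}

\section{The central value as a Fourier coefficient}

Put
\[
J=\sum_\rho\frac{\sin\pi\beta}{\cosh\pi\gamma}\ge0,\qquad\phi(t)=2\Im\log L(1+1/Q+it).
\]
Part (a) below is inequality (5.5) of \cite{ST} in substance, and goes back to \cite{HB}. We include it because it follows at once from the construction used for (b).

\begin{prop}\label{phase}
\textup{(a)} We have $L(\frac12)\ll|L(\frac32)|^2C^{1/4}e^{-J}$.

\textup{(b)} There is a smooth function $W$ with $W(t)\ll e^{-t^2/2}$ and $\int|W'|\ll1$ such that
\[
L(\tfrac12)\ll|L(\tfrac32+\tfrac2Q)|^2\,C^{1/4}\,\Big|\int_{\mathbb R}e^{i\phi(t)}e^{iQt/2}W(t)\,dt\Big|.
\]
\end{prop}

\begin{proof}
Write the functional equation as $L(s)=g(s)C^{1/2-s}\overline L(1-s)$. The function $g$ is holomorphic for $-2\le\sigma\le\vartheta/2$, and there Stirling's formula gives
\[
g(s)\ll\prod_j\Big(\frac{3+|\mu_j+it|}{3+|\mu_j|}\Big)^{1/2-\sigma}\le(1+|t|)^{3d}.
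\]
By Cauchy's formula, also $g'(s)\ll(1+|t|)^{3d}$ for $-1\le\sigma\le0$.

Let $0<\eta\le1/Q$. In the strip $-\eta\le\sigma\le1+\eta$ define
\[
R(s)=\prod_{j=1}^r\frac{s-1-i\tau_j}{s-1-2\eta-i\tau_j}\cdot\frac{s-i\tau_j}{s+2\eta-i\tau_j},\qquad
F(s)=\frac{R(s)L(s)}{L(1+2\eta+s)\,\overline L(2+2\eta-s)}.
\]
Each of the $2r$ quotients in $R$ has modulus at most $1$, and its derivative has modulus at most $2\eta/(\eta^2+(t-\tau_j)^2)$. Hence $|R|\le1$, and $\int|R'|\,dt\ll1$ on both edges. Also $|R(\frac12)|\gg1$, so
\begin{equation}\label{centre}
L(\tfrac12)\ll|L(\tfrac32+2\eta)|^2|F(\tfrac12)|.
\end{equation}
Both arguments in the denominator of $F$ have real part at least $1+\eta$, and $\xi/L_\infty$ is entire of order at most $1$. So $F$ is holomorphic in the closed strip and is $O_{L,\eta}(\exp|t|^{3/2})$ there. With $u(t)=L(1+\eta+it)/\overline{L(1+\eta+it)}$, its boundary values are
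\begin{equation}\label{edges}
F(s)=\frac{R(s)\,u(t)}{L(2+3\eta+it)}\quad(\sigma=1+\eta),\qquad
F(s)=\frac{R(s)g(s)C^{1/2-s}\,\overline{u(t)}}{\overline{L(2+3\eta+it)}}\quad(\sigma=-\eta).
\end{equation}

(a) By \eqref{edges} and Phragm\'en--Lindel\"of, $F(s)C^{(s-1)/2}(s+2)^{-3d}\ll1$ in the strip. The map $\omega(s)=\tan\frac{\pi(s-1/2)}{2(1+2\eta)}$ takes the strip conformally onto the unit disc, with $\omega(\frac12)=0$. Schwarz's lemma gives $F(\frac12)\ll C^{1/4}\prod|\omega(\rho)|$, where the product is over any finite collection of zeros. Let $\eta\to0$ and use \eqref{centre} together with
\[
\big|\tan\tfrac\pi2(\rho-\tfrac12)\big|^2=\frac{\cosh\pi\gamma-\sin\pi\beta}{\cosh\pi\gamma+\sin\pi\beta}\le\exp\Big(-\frac{2\sin\pi\beta}{\cosh\pi\gamma}\Big).
\]

(b) Take $\eta=1/Q$, so that $u=e^{i\phi}$. By Cauchy's theorem,
\[
F(\tfrac12)=\frac1{2\pi i}\Big(\int_{(1+\eta)}-\int_{(-\eta)}\Big)F(s)\,C^{(s-1/2)/2}\,\frac{e^{(s-1/2)^2}}{s-1/2}\,ds.
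\]
Insert \eqref{edges}. The first integral, and the complex conjugate of the second, both have the form $C^{1/4+\eta/2}\int u(t)e^{iQt/2}W(t)\,dt$. In each case $W$ has the stated properties, by the bounds for $R$, $g$, $1/L(2+3\eta+it)$ and their derivatives. Keep the larger of the two integrals and use \eqref{centre}.
\end{proof}

By (a) and the bound $N(\sigma,T)\ll_TQ$, it suffices to prove our theorems for large $Q$. We assume from now on that $Q$ is large.

For an absolutely convergent sum $G(t)=\sum c_\nu e^{i\nu t}$ with real frequencies $\nu$, put
\[
[G]^2=\sum_{k\in\mathbb Z}\Big(\sum_{k\le\nu<k+1}|c_\nu|\Big)^2.
\]
Expanding the square gives a form of Gallagher's lemma \cite{G}:
\begin{equation}\label{mv}
\int_{\mathbb R}|G(t)|^2e^{-t^2/2}dt\ll\sum_{\nu,\nu'}|c_\nu c_{\nu'}|e^{-(\nu-\nu')^2/2}\ll[G]^2.
\end{equation}
For $H\ge1$ define
\[
A(H)^2=\sum_{|k-Q/2|\le3H}b_k^2,\qquad E(H)^2=\frac1H+\sum_{k\ge0}\frac{b_k^2}{(H+k)^2}.
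\]

\begin{prop}\label{osc}
Suppose that
\begin{equation}\label{l2}
\sum_kb_k\ll Q\qquad\text{and}\qquad\sum_kb_k^2\ll Q.
\end{equation}
Then $L(\frac12)\ll|L(\frac32)|^2C^{1/4}\Delta/Q$ holds with $\Delta=\sqrt Q$. For any $1\le H_0\le Q/20$, it also holds with
\begin{equation}\label{Delta}
\Delta=1+A(H_0)+\sum_{\substack{H=2^jH_0,\ j\ge0\\ H\le Q/20}}A(H)E(H).
\end{equation}
\end{prop}

\begin{proof}
By \eqref{l2}, $L'/L(\sigma)\ll Q$ for $\sigma\ge\frac32$, so $|L(\frac32+\frac2Q)|\asymp|L(\frac32)|$. Write $I(G)=\int e^{i\phi}GW\,dt$. Integration by parts shows that the integral in Proposition \ref{phase}(b) is
\[
\ll\frac{1+|I(G_0)|}Q,\qquad\text{where}\quad G_0(t)=\phi'(t)e^{iQt/2}=2e^{iQt/2}\,\Re\frac{L'}L(1+1/Q+it).
\]
The frequencies of $G_0$ are $Q/2\pm\log n$, with coefficients of modulus $|\lambda(n)|\Lambda(n)n^{-1-1/Q}$. Thus $[G_0]\ll\sqrt Q$. By \eqref{mv} and Cauchy--Schwarz,
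\begin{equation}\label{triv}
I(G)\ll[G]
\end{equation}
for every $G$. This proves the first assertion.

We claim that if all frequencies of $G$ satisfy $|\nu|\ge H\ge1$, then
\begin{equation}\label{high}
I(G)\ll[G]\,E(H).
\end{equation}
Split the Dirichlet series for $\phi$ as $\phi_1+\phi_2$, according as $\log n<H$ or $\log n\ge H$. Then $[\phi_1']\ll HE(H)$ and $[\phi_2]\ll E(H)$. Since $|e^{i\phi}-e^{i\phi_1}|\le|\phi_2|$, replacing $\phi$ by $\phi_1$ in $I(G)$ costs $O([G]E(H))$, by \eqref{mv} and Cauchy--Schwarz. The antiderivative $\widetilde G=\sum c_\nu e^{i\nu t}/(i\nu)$ satisfies $[\widetilde G]\le[G]/H$, and Cauchy--Schwarz gives $\sup|\widetilde G|\ll[G]H^{-1/2}$. Hence
\[
\int e^{i\phi_1}GW\,dt=-\int e^{i\phi_1}\widetilde G\,(i\phi_1'W+W')\,dt\ll[\widetilde G][\phi_1']+\sup|\widetilde G|\ll[G]E(H),
\]
which proves \eqref{high}.

Now split $G_0$ into the part with $|\nu|<H_0$, the parts with $H\le|\nu|<2H$ for the values of $H$ in \eqref{Delta}, and a remainder in which $|\nu|>Q/20$. The first part contributes $O(A(H_0))$ by \eqref{triv}. Each dyadic part $G$ has $[G]\ll A(H)$, so it contributes $O(A(H)E(H))$ by \eqref{high}. The remainder contributes $\ll\sqrt Q\,E(Q/20)\ll1$, by \eqref{high} and \eqref{l2}.
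\end{proof}

\section{A sieve bound}

Let $\pi\in\cA(m)$. For prime powers $n$ put $w(n)=\lambda_\pi^*(n)\Lambda(n)/\log n$, so that
\[
Z(s):=L(s,\pi\times\widetilde\pi)=\exp\Big(\sum_nw(n)n^{-s}\Big),\qquad0\le w(n)\le m^2n^{1-\vartheta}.
\]
In this section $n,n_1,n_2,\dots$ denote prime powers.

\begin{prop}\label{sieve}
Let $0<\eps\le\frac12$ and $\ell\ge1$. If $\log x\ge(\frac32+\eps)Q^*_\pi$, then
\[
\sum_{\substack{n_1,\dots,n_\ell\ge x^\eps\\ x\le n_1\cdots n_\ell\le ex}}w(n_1)\cdots w(n_\ell)\ll_{m,\ell,\eps}\frac x{\log x}.
\]
In particular, $\sum_{x\le n\le ex}\lambda^*_\pi(n)\Lambda(n)\ll_{m,\eps}x$ in this range.
\end{prop}

For comparison, \cite[Theorem 2.4]{ST} requires $x\gg C(\pi\times\widetilde\pi)^{36m^2}$.

\begin{proof}
We may assume that $X=\log x$ is large. Define $\delta>0$ by $\frac13-3\delta=\frac1{3+2\eps}$, so that $Q_\pi^*/2\le(\frac13-3\delta)X$. Put $\eta=1/(\delta X)$ and $v(n)=w(n)n^{-1-\eta}$. By \eqref{A3},
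\begin{equation}\label{mean}
\sum_nv(n)\log n\le(\tfrac13-\delta)X.
\end{equation}

\emph{The sifted sequence.} Let $\mathbf k=(k_n)$ run over the finitely supported sequences of nonnegative integers indexed by the prime powers. Put $w(\mathbf k)=\prod w(n)^{k_n}/k_n!$ and $N\mathbf k=\prod n^{k_n}$. For a finite set $D$ of prime powers, write $D\mid\mathbf k$ if $k_n\ge1$ for all $n\in D$. For $\Re s>1$,
\begin{equation}\label{gen}
\sum_{\mathbf k:\,D\mid\mathbf k}\frac{w(\mathbf k)}{(N\mathbf k)^s}=Z(s)g_D(s),\qquad g_D(s)=\prod_{n\in D}\big(1-e^{-w(n)n^{-s}}\big).
\end{equation}
Let $\mathcal P=\{n<x^\eps:w(n)>0\}$, and let $\mathcal D$ be the family of subsets of $\mathcal P$ with product at most $x^{1/3}$. Put
\[
h(D)=\prod_{n\in D}(e^{w(n)/n}-1),\qquad\mathcal G=\sum_{D\in\mathcal D}h(D),\qquad
\omega_D=\frac{(-1)^{|D|}}{\mathcal G\,g_D(1)}\sum_{D\subset U\in\mathcal D}h(U).
\]
The $\omega_D$, for $D\in\mathcal D$, are Selberg's weights, and they have the usual properties:
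\[
\omega_\emptyset=1,\qquad|\omega_D|\le1,\qquad\sum_{D,D'\in\mathcal D}\omega_D\omega_{D'}g_{D\cup D'}(1)=1/\mathcal G.
\]
The second holds because $h(D)/g_D(1)=\sum_{U\subset D}h(U)$ and $\mathcal D$ is closed under taking subsets. For the third, the form equals $\sum_{U\in\mathcal D}h(U)^{-1}(\sum_{D\supset U}\omega_Dg_D(1))^2$, and the inner sum is $(-1)^{|U|}h(U)/\mathcal G$.

Fix $\Phi\in C_c^\infty(0,\infty)$ with $\Phi\ge\mathbf 1_{[1,e]}$. The sum in the proposition is at most
\[
\ell!\sum_{\mathbf k}w(\mathbf k)\,\Phi(N\mathbf k/x)\Big(\sum_{D\in\mathcal D,\ D\mid\mathbf k}\omega_D\Big)^2.
\]
Apply Mellin inversion and \eqref{gen}, and move the contour to $\Re s=1-\vartheta$. The pole at $s=1$ contributes $O(\varrho x/\mathcal G)$, where $\varrho=\operatorname{Res}_{s=1}Z(s)$.

\emph{The new contour.} Here $|1-e^{-w(n)n^{-s}}|\le e^{m^2}w(n)n^{\vartheta-1}$. A set $U$ arises as $D\cup D'$ in at most $3^{|U|}$ ways, and its product is then at most $x^{2/3}$. So
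\[
\sum_{D,D'\in\mathcal D}|g_{D\cup D'}(s)|\le x^{2\vartheta/3}\exp\Big(3e^{m^2}\sum_{n<x}\frac{w(n)}n\Big).
\]
In the last sum the terms $n\le\sqrt X$ contribute $O(\sqrt X)$, and the others contribute $O(X/\log X)$ by \eqref{mean}. By \eqref{A5}, $Z(s)\ll x^{(1/3-2\delta)\vartheta}(1+|t|)^{m^2}$. The integral is therefore $\ll x^{1-2\delta\vartheta+o(1)}\ll x/X$.

\emph{The main term.} Form a random set $D\subset\mathcal P$ by including each $n$ independently with probability $1-e^{-v(n)}\le v(n)$. By \eqref{mean} and Markov's inequality, $D\in\mathcal D$ with probability at least $3\delta$. A given $D$ has probability at most $h(D)\exp(-\sum_{n\in\mathcal P}v(n))$. Also $\sum_{n\ge x^\eps}v(n)\le1/(3\eps)$ by \eqref{mean}. Hence
\[
\mathcal G\ge3\delta\exp\Big(\sum_{n\in\mathcal P}v(n)\Big)\gg Z(1+\eta).
\]
By \eqref{A3}, the derivative of $\log((\sigma-1)Z(\sigma))$ is at least $-Q_\pi^*/2-O(1)$ on $(1,1+\eta]$. Thus $\eta Z(1+\eta)\gg\varrho$, and $\varrho/\mathcal G\ll1/X$ as required.
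\end{proof}

\section{Proofs of Theorems \ref{T1} and \ref{T2}}

\begin{proof}[Proof of Theorem \ref{T1}]
By \eqref{A2}, $|\lambda_\pi(n)|\le mn^{(1-\vartheta)/2}$, so $L(\frac32,\pi)\ll1$. By Cauchy--Schwarz, \eqref{A2} and Chebyshev's bound,
\begin{equation}\label{bk}
b_k^2\ll\sum_{e^k\le n<e^{k+1}}\frac{\lambda_\pi^*(n)\Lambda(n)}{n^{1+2/Q}}.
\end{equation}
Together with $|\lambda_\pi|\le\frac12(1+\lambda_\pi^*)$, \eqref{A1} and \eqref{A3}, this gives \eqref{l2}. At this point Proposition~\ref{osc} already yields $L(\frac12,\pi)\ll C^{1/4}Q^{-1/2}$.

To go further, put $\ell=6m+1$. We claim that
\begin{equation}\label{holder}
A(H)^2\ll Q\,(H/Q)^{1/\ell}\qquad(1\le H\le Q/20).
\end{equation}
For $H\ge Q/(16\ell)$ this follows from \eqref{l2}. For smaller $H$, let $V=\sum w(n)/n$, summed over the prime powers with $|\log n-Q/2|\le4H$. Then $A(H)^2\ll QV$ by \eqref{bk}. The logarithm of a product of $\ell$ such prime powers lies in
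\[
[\ell Q/2-4\ell H,\ \ell Q/2+4\ell H]\subset[(3m+\tfrac14)Q,\ (3m+\tfrac34)Q].
\]
Take $\eps=1/(16m)$, and let $\log x$ lie in this interval. By \eqref{A1},
\[
(\tfrac32+\eps)Q_\pi^*\le(3m+\tfrac18)Q+O(1)\le\log x.
\]
Moreover each $n$ occurring in $V$ has $\log n\ge Q/4\ge\eps\log x$. So Proposition \ref{sieve} applies to $O(H)$ intervals $[x,ex]$ that cover all the products, and gives $V^\ell\ll H/Q$. This proves \eqref{holder}.

By \eqref{l2}, $E(H)\ll\sqrt Q/H$ for $H\le Q$. Take $H_0=\sqrt Q$ in \eqref{Delta}. Then
\[
\Delta\ll\sum_{j\ge0}\sqrt Q\,\big(2^j/\sqrt Q\big)^{1/(2\ell)}2^{-j}\ll Q^{\frac12-\frac1{4\ell}}.
\]
Since $4\ell=24m+4$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
(a) Here $L(\frac32)\ll1$ and $b_k\ll e^{-k/Q}$. So \eqref{l2} holds, $A(H)\ll H^{1/2}$, and $E(H)\ll H^{-1/2}$. Taking $H_0=1$ in \eqref{Delta} gives $\Delta\ll\log Q$.

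(b) Temperedness gives $\lambda^*_\pi\le m^2$, so $|\lambda_{\pi\times\pi'}|^2\le m^2\lambda^*_{\pi'}$. As above, $L(\frac32)\ll1$, and \eqref{bk} holds with $\lambda^*_{\pi'}$ in place of $\lambda_\pi^*$. Put $K=2Q^*_{\pi'}$. By \eqref{A1} we have $K\ll Q$, which gives the second inequality in (b). By \eqref{A3} and \eqref{A4}, condition \eqref{l2} holds. If $K>Q/20$, we use $\Delta=\sqrt Q\ll\sqrt K$.

Suppose that $K\le Q/20$. We have $\sum_{k<K}b_k^2\ll K$ by \eqref{A3} with $\eta=1/K$, and $b_k\ll1$ for $k\ge K$ by Proposition \ref{sieve}. Therefore $A(H)\ll H^{1/2}$ and $E(H)\ll H^{-1/2}$ for $K\le H\le Q/20$. Taking $H_0=K$ gives $\Delta\ll\sqrt K+\log Q$.
\end{proof}

\section{Zeros near the $1$-line, and the proof of Theorem \ref{T3}}

\begin{prop}\label{dens}
Let $L$ be an $L$-function. Suppose that, for some constants $a_1,a_2,B>0$,
\begin{equation}\label{hyp}
\sum_n\frac{|\lambda(n)|\Lambda(n)}{n^{1+\eta}}\le a_1Q+\frac B\eta\quad(0<\eta\le1),\qquad\sum_{k\ge a_2Q}b_k^2\le BQ.
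\end{equation}
Put $c=5+10a_1+3a_2$. Then for every $\eps>0$, with implied constants depending also on $a_1,a_2,B,\eps$:
\begin{enumerate}
\item[(a)] $N(\sigma,T)\ll_TC^{(c+\eps)(1-\sigma)}$ for $\frac12\le\sigma\le1$ and $T\ge1$;
\item[(b)] $L(\frac12)\ll|L(\frac32)|^2C^{1/4}Q^{-1/(2c)+\eps}$.
\end{enumerate}
\end{prop}

We need an elementary inequality.

\begin{lem}\label{num}
For $x\ge1$ we have $f(x):=\int_1^2\log\big|\frac{x+v}{x-v}\big|\,dv\le5/x$.
\end{lem}

\begin{proof}
Expanding the logarithm in powers of $v/x$ shows that $xf(x)$ decreases for $x\ge2$. So let $x=1+y$ with $0\le y\le1$. By concavity, $\int_1^2\log(x+v)\,dv\le\log\frac72$ and
\[
-\int_1^2\log|x-v|\,dv=1-y\log y-(1-y)\log(1-y)\le1+\log5-y\log4,
\]
the right side being the tangent at $y=\frac45$. Hence
\[
xf(x)\le x(1+\log70-x\log4)\le\frac{(1+\log70)^2}{4\log4}<5.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{dens}\textup{(a)}]
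Since $N(\sigma,T)\ll_TQ$, we may assume that $1-\sigma\le(\log Q)/Q$. Let $\eta=A_0/Q$, where $A_0\ge1$ is a large constant, and put $Y=1-\sigma+\eta$. We use the variable $z=1+\eta-s$.

Let $\mathcal Z$ be the multiset consisting of the points $1+\eta-\rho$ and the points $\eta-i\tau_j$. All have real part at least $\eta$. If $A_0$ and $Q$ are large enough, then \eqref{had} and \eqref{hyp} give
\begin{equation}\label{poisson}
\sum_{\alpha\in\mathcal Z}\Re\frac1{\alpha+it}\le M:=(\tfrac12+a_1+\eps)Q\qquad(|t|\le T).
\end{equation}
Let $\mathcal Z_0\subset\mathcal Z$ correspond to the zeros counted by $N(\sigma,T)$. Its points have real part at most $Y$. We note that
\begin{equation}\label{mult}
\text{any disc of radius $2Y$ contains $O((QY)^2)$ points of $\mathcal Z_0$.}
\end{equation}
Indeed, if $-t$ is the ordinate of one of these points, then each of them contributes at least $\eta/(17Y^2)$ to \eqref{poisson}.

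\emph{Step 1: a holomorphic function of small mean square.}
Let $\mathcal B$ be the Blaschke product of the right half-plane with zeros $\mathcal Z$, so that $|\mathcal B(z)|=\prod_\alpha|z-\alpha|/|z+\bar\alpha|$. It converges by \eqref{poisson}. Put $K=\lceil a_2Q\rceil$ and
\[
D(z)=-\frac{L'}L(1+\eta-z)-\sum_{n<e^K}\frac{\lambda(n)\Lambda(n)}{n^{1+\eta-z}},\qquad\mathcal H(z)=\mathcal B(z)D(z)e^{-Kz+z^2}.
\]
In the strip $0\le\Re z\le\vartheta/2$, the poles of $D$ are simple and lie in $\mathcal Z$. So $\mathcal H$ is holomorphic there. In this strip $|\mathcal B(z)/(z-\alpha)|\le1/\eta$ for each $\alpha\in\mathcal Z$, and $e^{-Kz}$ times the finite sum is $O(Q)$. Thus \eqref{pf} gives $\mathcal H(y+it)\ll Q^2(1+|t|)e^{-t^2}$.

By Plancherel's theorem and H\"older's inequality, $S(y)=\int|\mathcal H(y+it)|^2dt$ is log-convex. We have $S(\vartheta/2)\ll Q^4$. On $\Re z=0$ the function $D$ is the tail $n\ge e^K$ of the Dirichlet series, so $S(0)\ll Q$ by \eqref{mv} and \eqref{hyp}. Hence $S(y)\ll Q^{1+6y/\vartheta}\ll Q$ for $0\le y\le3Y$, and
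\begin{equation}\label{area}
\iint_{0\le\Re z\le3Y}|\mathcal H|^2\ll QY.
\end{equation}

\emph{Step 2: each zero forces a large value.}
By \eqref{mult} we may discard the points of $\mathcal Z_0$ within $2Y$ of some $\eta-i\tau_j$. Let $\alpha_0$ be a remaining point, and put $y_0=\Re\alpha_0\in[\eta,Y]$. We find a circle around $\alpha_0$ on which $\mathcal B$ is not too small, by the classical device of averaging over the radius.

Let $\operatorname{dist}$ denote distance in the hyperbolic metric $|dz|/\Re z$, so that
\[
|z-\alpha|/|z+\bar\alpha|=\tanh\big(\tfrac12\operatorname{dist}(z,\alpha)\big).
\]
Put $x_\alpha=\exp\operatorname{dist}(\alpha,\alpha_0)$. Harnack's inequality gives $\Re\frac1{\alpha-i\Im\alpha_0}\ge\frac1{x_\alpha y_0}$. By \eqref{poisson}, therefore,
\[
\sum_{\alpha\in\mathcal Z}1/x_\alpha\le MY.
\]
For $1<v\le2$, let $\Gamma_v$ be the hyperbolic circle with centre $\alpha_0$ and radius $\log v$. It is the Euclidean circle with diameter $[y_0/v,vy_0]+i\Im\alpha_0$. For $z\in\Gamma_v$ we have $\operatorname{dist}(z,\alpha)\ge|\log(x_\alpha/v)|$, and so
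\[
-\log|\mathcal B(z)e^{-Kz}|\le KvY+\sum_\alpha\log\Big|\frac{x_\alpha+v}{x_\alpha-v}\Big|.
\]
By Lemma \ref{num}, the average of the right side over $v$ is at most $(\frac32K+5M)Y$. Fix a $v$ for which the right side is at most this. In particular $\Gamma_v$ avoids $\mathcal Z$.

The circle $\Gamma_v$ encloses $\alpha_0$ and none of the points $\eta-i\tau_j$. All residues of $D$ inside it are thus positive integers, and $|\oint_{\Gamma_v}D\,dz|\ge2\pi$. Its length is at most $2\pi Y$, so $|D(z_0)|\ge1/Y$ at some $z_0\in\Gamma_v$. Therefore
\[
|\mathcal H(z_0)|^2\gg_TY^{-2}e^{-(3K+10M)Y}.
\]

\emph{Step 3: counting.}
The disc of radius $\eta/2$ about $z_0$ lies in $0\le\Re z\le3Y$ and within $2Y$ of $\alpha_0$. By subharmonicity, the integral of $|\mathcal H|^2$ over it is $\gg_T(QY)^{-2}e^{-(3K+10M)Y}$. By \eqref{mult}, no point lies in more than $O((QY)^2)$ of these discs. Comparison with \eqref{area} gives
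\[
N(\sigma,T)\ll_T(QY)^5e^{(3K+10M)Y}\ll e^{(c+11\eps)QY}\ll C^{(c+11\eps)(1-\sigma)}.
\]
Since $\eps$ is arbitrary, (a) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dens}\textup{(b)}]
By Proposition \ref{phase}(a), it suffices to prove $J\ge(\frac1{2c}-O(\eps))\log Q$. We may thus assume that $J\le\log Q$. Splitting at $|\gamma|=\frac1{2\pi}\log Q$, we obtain
\begin{equation}\label{few}
\sum_\rho\frac{\sin\pi\beta}{1+\gamma^2}\ll\sqrt Q\,J+\frac Q{\log Q}\ll\frac Q{\log Q}.
\end{equation}

We first find the density of the ordinates $\gamma$. Put $P(t)=\frac1{1+t^2}+\frac2{4+t^2}$. For $0\le\beta\le1$,
\[
\frac{2-\beta}{(2-\beta)^2+t^2}+\frac{1+\beta}{(1+\beta)^2+t^2}=P(t)+O\Big(\frac{\sin\pi\beta}{1+t^2}\Big),
\]
because the left side equals $P(t)$ at $\beta=0,1$ and has $\beta$-derivative $O(1/(1+t^2))$. So \eqref{had} at $s=2+it$ and the symmetry of the zeros give
\begin{equation}\label{sym}
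\sum_\rho P(\gamma-t)=Q+O\Big(\log(2+|t|)+\sum_\rho\frac{\sin\pi\beta}{1+(\gamma-t)^2}\Big).
\end{equation}
Choose a Schwartz function $\psi$ with compactly supported Fourier transform such that
\[
\Big|\psi(t)-\frac1{\cosh\pi t}\Big|\le\frac\eps{1+t^2}.
\]
We have $\widehat P(v)=\pi(e^{-|v|}+e^{-2|v|})$. Thus $\widehat\psi/\widehat P$ is continuous, compactly supported, and smooth up to $0$ from each side. Its inverse transform $\chi$ satisfies $\chi*P=\psi$, and two integrations by parts give $\chi(t)\ll_\eps1/(1+t^2)$. Integrating \eqref{sym} against $\chi$ and using \eqref{few}, we get
\[
\sum_\rho\psi(\gamma)=\frac Q{2\pi}\int\psi+O_\eps\Big(\frac Q{\log Q}\Big).
\]
Now $\int dt/\cosh\pi t=1$ and $\sum_\rho1/(1+\gamma^2)\ll Q$. Hence, for a suitable $T=T(\eps)$ and all large $Q$,
\[
\sum_{|\gamma|\le T}\frac1{\cosh\pi\gamma}\ge\Big(\frac1{2\pi}-O(\eps)\Big)Q.
\]
Let $y=(\log Q)/((c+2\eps)Q)$. By (a) and symmetry, only $o(Q)$ of these zeros have $\beta\notin[y,1-y]$. Therefore
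\[
J\ge\sin(\pi y)\Big(\frac1{2\pi}-O(\eps)\Big)Q\ge\Big(\frac1{2c}-O(\eps)\Big)\log Q.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
For $L(s,\pi\times\pi')$ we may take $a_1=1$, by \eqref{A4}. Since $m'/m+m/m'\ge2$, \eqref{A1} shows that one of the two representations, say $\pi$, has $Q^*_\pi\le2Q+O(1)$. By \eqref{A2} and Cauchy--Schwarz,
\[
b_k^2\le\Big(\sum_{e^k\le n<e^{k+1}}\frac{\lambda^*_\pi(n)\Lambda(n)}n\Big)\Big(\sum_{e^k\le n<e^{k+1}}\frac{\lambda^*_{\pi'}(n)\Lambda(n)}{n^{1+2/Q}}\Big).
\]
For $k\ge3.1\,Q$ the first factor is $O(1)$, by Proposition \ref{sieve} with $\eps=1/40$. The sum of the second factor over all $k$ is $O(Q)$, by \eqref{A1} and \eqref{A3}. So \eqref{hyp} holds with $a_2=3.1$, and $c=24.3$. As $c<25$ and $2c<49$, Proposition \ref{dens} gives both bounds.

The members of $\mathcal S(d)$ are $L$-functions in our sense, with $\vartheta=1/(2d)$. By definition \cite[(1.9), (1.10)]{ST}, they satisfy the first condition in \eqref{hyp} with $a_1=d$, and they satisfy $\sum_{x<n\le ex}|\lambda(n)|\Lambda(n)\ll_d x$ for $x\gg_dC^{144d^3}$. Thus $b_k\ll e^{-k/Q}$ for $k\ge a_2Q$, where $a_2=144d^3+\frac12$. Now $c=432d^3+10d+\frac{13}2<450d^3$, and Proposition \ref{dens} completes the proof.
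\end{proof}

\end{document}
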